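# Majorisation under contractions: all constant-curvature planes, and a near-linear bound in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aishwarya and Li conjectured that $\mu*\gamma_s$ is majorised by $T_\#\mu*\gamma_s$ for every 1-Lipschitz map $T$ of $\mathbb R^n$. They proved this for $n\le2$, and in higher dimensions they proved the comparison for energies in the pressure class of order $\lceil n/2\rceil$. We strengthen these results in three ways.

- We extend the two-dimensional theorem to the sphere and the hyperbolic plane, for all bounded radially nonincreasing kernels. This proves the Kneser–Poulsen conjecture on both surfaces.
- For maps satisfying one quadratic relation, we lower the order to $\lfloor n/2\rfloor$. For these maps the full conjecture holds in $\mathbb R^3$.
- For arbitrary maps of $\mathbb R^n$, we remove the pressure condition at the cost of a factor $O(n\log n)$. The Kneser–Poulsen inequality for unions holds up to the same factor, in place of Kneser's $3^n$.

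## 1. Introduction

### 1.1 The problem

Let $M$ be a Euclidean space, the sphere $\mathbb S^2$ or the hyperbolic plane $\mathbb H^2$, with distance $d$. A *profile* is a bounded nonincreasing function $\kappa:[0,\infty)\to[0,\infty)$ with $\int_M\kappa(d(z,x))\,dz<\infty$. For a probability measure $\mu$ put
$$\kappa*\mu(z)=\int\kappa(d(z,x))\,d\mu(x).$$
The Gaussian density $\gamma_s$ of variance $s$ is given by a profile, and so are the heat kernels of $\mathbb S^2$ and $\mathbb H^2$ [CY].

Throughout, $T:\operatorname{supp}\mu\to M$ is 1-Lipschitz and $U:[0,\infty)\to\mathbb R$ is convex with $U(0)=0$. We study the inequality
$$\int_M U(\kappa*\mu)\le\int_M U(\kappa*T_\#\mu).\tag{1}$$
Aishwarya and Li [AL, Conjecture 1.1] conjectured (1) for Gaussians on $\mathbb R^n$.

Let $\mathcal C$ be the set of concave functions $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$. The two convolutions in (1) have the same integral and take values in $[0,\kappa(0)]$. On that interval $U(t)=bt-\Phi(t)$ for some $b\in\mathbb R$ and $\Phi\in\mathcal C$. Hence (1) for all $U$ is equivalent to
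$$\int_M\Phi(\kappa*T_\#\mu)\le\int_M\Phi(\kappa*\mu)\qquad\text{for all }\Phi\in\mathcal C.\tag{2}$$
By piecewise linear interpolation, every $\Phi\in\mathcal C$ is an increasing limit of nonnegative combinations of the functions $\min(t,a)$, $a>0$. It therefore suffices to treat those.

We call $(y_i)_{i\le N}$ a *contraction* of $(x_i)_{i\le N}$ if $d(y_i,y_j)\le d(x_i,x_j)$ for all $i,j$. The Kneser–Poulsen conjecture says that then, for all radii $r_i$,
$$\operatorname{vol}\bigcup_iB(y_i,r_i)\le\operatorname{vol}\bigcup_iB(x_i,r_i),\qquad
\operatorname{vol}\bigcap_iB(y_i,r_i)\ge\operatorname{vol}\bigcap_iB(x_i,r_i).\tag{3}$$

### 1.2 Best previous results

**Energies.** The pressure of $U$ is $P(\rho)=\rho U'_+(\rho)-U(\rho)$. For $k\ge1$, the class $\mathcal{PC}_k$ consists of the convex $U$ for which all $k$-th order forward differences of $t\mapsto P(e^t)$ are nonnegative. These classes decrease with $k$, and $\mathcal{PC}_1$ contains every convex $U$.

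For Gaussians, [AL, Theorems 1.2 and 1.3] prove (1) for all $U$ when $n\le2$, and for $U\in\mathcal{PC}_{\lceil n/2\rceil}$ in general. Their argument also covers all $U$ when $T$ can be realised by a continuous contraction in $\mathbb R^{n+2}$.

**Euclidean balls.** The inequalities (3) are known for continuous contractions (Csikós [Cs98, Cs01]) and in $\mathbb R^2$ (Bezdek and Connelly [BC02]). In $\mathbb R^n$ they were recently proved for $n+4$ balls by Wu and Peng [WP], and for $n+5$ balls by Arman, Bondarenko, Prymak and Radchenko [ABPR]. The latter paper also treats contractions that factor through a configuration whose boundary spheres share a point. For arbitrary contractions in high dimension, the best bound I know of is Kneser's [K]: the volume of the union grows by a factor of at most $3^n$.

**Curved surfaces.** On $\mathbb S^2$ and $\mathbb H^2$ the known cases of (3) are as follows; see the survey [BLN].

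- Continuous contractions [Cs01].
- Hemispheres [BC04].
- Unions with simply connected interior, and connected intersections on $\mathbb S^2$ (Gorbovickis [G]).
- Intersections in $\mathbb H^2$ (Csikós and Horváth [CH]).

### 1.3 New results

**Theorem A.** *Let $M$ be $\mathbb R^2$, $\mathbb S^2$ or $\mathbb H^2$. Then (1) holds for every profile and all $\mu$, $T$, $U$. Both inequalities (3) hold in $M$ for every contraction and all radii.*

Theorem 1.2 of [AL] is the flat Gaussian case. The new content is the two curved cases. Among complete connected Riemannian surfaces, (3) can hold only on these three, up to scaling [CK].

**Theorem B.** *Let $n\ge3$, let $\mu$ be a probability measure on $\mathbb R^n$, and let $T:\operatorname{supp}\mu\to\mathbb R^n$ be 1-Lipschitz. Suppose that for some $x_0,y_0\in\mathbb R^n$ and $c\in\mathbb R$,*
$$|x-x_0|^2-|Tx-y_0|^2=c\qquad\text{for all }x\in\operatorname{supp}\mu.\tag{Q}$$

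1. *If $n=3$, then (1) holds for every profile and every convex $U$. Both inequalities (3) hold for any number of points $x_i\in\operatorname{supp}\mu$, with $y_i=Tx_i$ and arbitrary radii.*
2. *For every $n\ge3$, (1) holds for Gaussians and all $U\in\mathcal{PC}_{\lfloor n/2\rfloor}$.*

Part 2 is new for odd $n$. Condition (Q) holds, for example, if $T$ preserves the distances to one point. It also holds if $\operatorname{supp}\mu$ and its image each lie on a sphere.

**Theorem C.** *There is an absolute constant $C$ with the following property. In $\mathbb R^n$, $n\ge2$, for every profile, all $\mu$ and $T$, and every $\Phi\in\mathcal C$,*
$$\int\Phi(\kappa*T_\#\mu)\le Cn\log n\int\Phi(\kappa*\mu).$$
*Moreover, for every contraction and all radii,*
$$\operatorname{vol}\bigcup_iB(y_i,r_i)\le Cn\log n\cdot\operatorname{vol}\bigcup_iB(x_i,r_i).$$
*If $\max r_i\le2\min r_i$, the last factor can be replaced by $2000\,n$.*

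Thus a contraction increases the volume radius of a union of balls by a factor of at most $1+O(\log n/n)$, where Kneser's bound gives $3$.

**What is not proved.** For arbitrary $T$ in $\mathbb R^n$, $n\ge3$, inequality (2) with constant $1$ remains open. For $\Phi=\min(\cdot,a)$, Theorem C is informative when $\int\Phi(\kappa*\mu)$ is a small fraction of the total mass. This is the range from which [AL] derive the Kneser–Poulsen inequality.

## 2. A Laplace transform criterion

Call a pair of configurations $(x_i)_{i\le N}$, $(y_i)_{i\le N}$ in $M$ *good* if, for all profiles $\kappa_1,\dots,\kappa_N$ and all $a>0$,
$$\int_M\min\Big(a,\sum_i\kappa_i(d(z,y_i))\Big)dz\le\int_M\min\Big(a,\sum_i\kappa_i(d(z,x_i))\Big)dz.\tag{4}$$

**Lemma 1.** *A good pair satisfies (3). If $(x_i),(Tx_i)$ is good for every finite family in $\operatorname{supp}\mu$, then (1) holds for every profile and every convex $U$.*

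*Proof.* Take $\kappa_i=\mathbf 1_{[0,r_i]}$, and assume $N\ge2$. The choice $a=1$ gives the union inequality. The choice $a=N-1$ gives the intersection inequality, because
$$\int\min\Big(N-1,\sum_i\mathbf 1_{B_i}\Big)=\sum_i\operatorname{vol}B_i-\operatorname{vol}\bigcap_i B_i.$$

For the second claim, choose finitely valued Borel maps $\pi_m:\operatorname{supp}\mu\to\operatorname{supp}\mu$ converging pointwise to the identity. By (4), the inequality in (2) holds for $(\pi_m)_\#\mu$ and $\Phi=\min(\cdot,a)$.

The map $x\mapsto\kappa(d(\cdot,x))$ is bounded and continuous from $M$ to $L^1(M)$. Hence $\kappa*(\pi_m)_\#\mu\to\kappa*\mu$ and $\kappa*(T\pi_m)_\#\mu\to\kappa*T_\#\mu$ in $L^1$. Since $\min(\cdot,a)$ is 1-Lipschitz, the inequality passes to the limit. ∎

Put $\varphi(r)=r^2$, $-\cos r$ or $\cosh r$ in the Euclidean, spherical or hyperbolic case respectively. In each case $\varphi$ is an increasing function of the distance. Let $\nu_x$ be the image of the volume measure under
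$$z\longmapsto\big(\varphi(d(z,x_i))\big)_{i\le N}\in\mathbb R^N,$$
and define $\nu_y$ likewise.

For a positive measure $\beta$ on $\mathbb R^N$, write $\hat\beta(\alpha)=\int e^{-\langle\alpha,h\rangle}d\beta(h)$. Call $\beta$ *admissible* if both of the following hold:

- $\hat\beta$ is finite on $(0,\infty)^N$;
- $\operatorname{supp}\beta\cap\{\min_ih_i\le R\}$ is bounded for every $R$.

The measures $\nu_x$ and $\nu_y$ are admissible.

**Lemma 2.** *Suppose there are numbers $\delta_{ij}\ge0$ and an admissible positive measure $\beta$ such that*
$$\hat\nu_y(\alpha)-\hat\nu_x(\alpha)=\Big(\sum_{i<j}\delta_{ij}\alpha_i\alpha_j\Big)\hat\beta(\alpha)\qquad\text{for all }\alpha\in(0,\infty)^N.\tag{5}$$
*Then the pair $(x_i),(y_i)$ is good.*

*Proof.* Both sides of (5) are holomorphic on the set where all $\operatorname{Re}\alpha_i>0$, so (5) holds there. It says that
$$\int F\,d\nu_y-\int F\,d\nu_x=\sum_{i<j}\delta_{ij}\int\partial_i\partial_jF\,d\beta\tag{6}$$
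for $F(h)=e^{-\langle\alpha,h\rangle}$.

Let $F\in C_c^\infty(\mathbb R^N)$. Fourier inversion, applied to $e^{h_1+\dots+h_N}F(h)$, writes $F$ as an integral of such exponentials over $\operatorname{Re}\alpha=(1,\dots,1)$ against a Schwartz function. By Fubini's theorem, (6) holds for $F$. Using a cutoff and the support condition, (6) extends to every smooth $F$ that vanishes on a set $\{\min_ih_i>R\}$.

Now take $F(h)=\Phi(\sum_i\psi_i(h_i))$ with $\Phi\in\mathcal C$ smooth. Here each $\psi_i:\mathbb R\to[0,\infty)$ is smooth, nonincreasing and zero for large arguments. For $i\ne j$,
$$\partial_i\partial_jF=\Phi''\,\psi_i'\,\psi_j'\le0.$$
Hence $\int F\,d\nu_y\le\int F\,d\nu_x$.

Mollifying $\min(t,a)$ in the variable $a$ gives smooth functions $\Phi\in\mathcal C$ with $\Phi(t)\le t$ that converge to $\min(t,a)$. Dominated convergence then gives (4) for $\kappa_i=\psi_i\circ\varphi$.

Finally, every profile is an $L^1(M)$ limit of such functions: approximate it by a positive combination of indicators of balls, and smooth each indicator. Both sides of (4) are continuous under this approximation. ∎

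Formula (6) is an analogue of the interpolation formula behind Slepian's Gaussian comparison inequality. Testing on exponentials plays the role that testing on integer powers plays in [AL].

## 3. Proof of Theorem A

By Lemmas 1 and 2, it suffices to verify (5) for every contraction.

### 3.1 The sphere

Regard $x_i,y_i$ as unit vectors in $\mathbb R^3$. Put $\xi=\sum\alpha_ix_i$, $\eta=\sum\alpha_iy_i$, $a=|\xi|$ and $b=|\eta|$. The diagonal terms of $b^2-a^2$ cancel, so
$$b^2-a^2=\sum_{i<j}\delta_{ij}\alpha_i\alpha_j,\qquad\delta_{ij}=2\big(\cos d(y_i,y_j)-\cos d(x_i,x_j)\big)\ge0.$$
For $t>0$,
$$\frac{\sinh ta}{a}=\frac t{4\pi}\int_{\mathbb S^2}e^{t\langle z,\xi\rangle}dz,\tag{7}$$
where the left side is read as $t$ when $a=0$. In particular $\hat\nu_x=4\pi\sinh(a)/a$ and $\hat\nu_y=4\pi\sinh(b)/b$.

The functions $f(t)=\sinh(ta)/a$ and $g(t)=\sinh((1-t)b)/b$ satisfy $(fg'-f'g)'=(b^2-a^2)fg$. Integrating over $[0,1]$ gives
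$$\frac{\sinh b}{b}-\frac{\sinh a}{a}=(b^2-a^2)\int_0^1\frac{\sinh ta}{a}\cdot\frac{\sinh (1-t)b}{b}\,dt.$$
Insert (7) for both factors. This gives (5), where $\beta$ is the image of the measure $\frac1{4\pi}t(1-t)\,dt\,dz\,dz'$ on $[0,1]\times\mathbb S^2\times\mathbb S^2$ under
$$h_i=-t\langle z,x_i\rangle-(1-t)\langle z',y_i\rangle.$$
This $\beta$ is positive, finite and compactly supported, hence admissible.

The computation is Duhamel's formula for the wave equation in $\mathbb R^3$. The positivity of $\beta$ is the positivity of Kirchhoff's propagator.

### 3.2 The hyperbolic plane

In the hyperboloid model, $\cosh d(z,x)=[z,x]$, where $[\cdot,\cdot]$ is the Lorentz form of signature $(+,-,-)$. The vector $\xi=\sum\alpha_ix_i$ is future timelike. So it equals $a$ times a point of $\mathbb H^2$, where $a>0$ and
$$a^2=\sum_{i,j}\alpha_i\alpha_j\cosh d(x_i,x_j).$$
Define $b$ in the same way from the $y_i$. Then
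$$a^2-b^2=\sum_{i<j}\delta_{ij}\alpha_i\alpha_j,\qquad\delta_{ij}=2\big(\cosh d(x_i,x_j)-\cosh d(y_i,y_j)\big)\ge0.$$
Polar coordinates about $\xi/a$ give, for $t>0$,
$$\frac t{2\pi}\int_{\mathbb H^2}e^{-t[z,\xi]}dz=t\int_0^\infty e^{-ta\cosh r}\sinh r\,dr=\frac{e^{-ta}}a.\tag{8}$$
In particular $\hat\nu_x=2\pi e^{-a}/a$ and $\hat\nu_y=2\pi e^{-b}/b$.

Splitting the following integral at $0$ and $1$, one checks that
$$\frac{e^{-b}}b-\frac{e^{-a}}a=\frac{a^2-b^2}2\int_{\mathbb R}\frac{e^{-|t|a}}a\cdot\frac{e^{-|1-t|b}}b\,dt.$$
Insert (8) for both factors. This gives (5), where $\beta$ is the image of the measure $\frac1{4\pi}|t(1-t)|\,dt\,dz\,dz'$ on $\mathbb R\times\mathbb H^2\times\mathbb H^2$ under
$$h_i=|t|\cosh d(z,x_i)+|1-t|\cosh d(z',y_i).$$
The transform $\hat\beta$ is finite because the last integral converges. On the support of $\beta$ we have $0\le h_i\le e^{d(x_i,x_j)}h_j$ for all $i,j$. Hence $\beta$ is admissible.

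### 3.3 Euclidean space

For use in Section 4, let $M=\mathbb R^D$ and suppose that $x_i,y_i\in\mathbb R^n\subseteq\mathbb R^D$. Put
$$\lambda=\sum_i\alpha_i,\qquad q_x=\sum_{i<j}\alpha_i\alpha_j|x_i-x_j|^2,$$
and define $q_y$ likewise. Then $q_x-q_y=\sum_{i<j}\delta_{ij}\alpha_i\alpha_j$ with $\delta_{ij}\ge0$.

Completing the square gives $\hat\nu_x=(\pi/\lambda)^{D/2}e^{-q_x/\lambda}$. Therefore
$$\hat\nu_y-\hat\nu_x=(q_x-q_y)\,\pi^{D/2}\lambda^{-D/2-1}\int_0^1e^{-(tq_x+(1-t)q_y)/\lambda}dt.$$
Write $e^{-tq_x/\lambda}$ and $e^{-(1-t)q_y/\lambda}$ as Gaussian integrals over $\mathbb R^n$. This yields
$$\hat\nu_y-\hat\nu_x=(q_x-q_y)\,\pi^{D/2-n}\lambda^{n-1-D/2}\int_0^1\!\!\iint(t(1-t))^{n/2}e^{-\sum_i\alpha_iH_i}\,dz\,dz'\,dt,\tag{9}$$
where $z,z'\in\mathbb R^n$ and
$$H_i=t|z-x_i|^2+(1-t)|z'-y_i|^2.$$
The triangle inequality in $\mathbb R^{2n}$ gives
$$|\sqrt{H_i}-\sqrt{H_j}|\le|x_i-x_j|.\tag{10}$$

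For $D=n=2$ the power of $\lambda$ in (9) is zero. So (9) has the form (5), and $\beta$ is admissible by (10). This completes the proof of Theorem A. ∎

## 4. Proof of Theorem B

The power of $\lambda$ in (9) vanishes when $D=2n-2$, which is the range of the Bezdek–Connelly lifting used in [AL]. Under (Q), the integration in $t$ absorbs a further factor $\sqrt\lambda$. The next lemma is the reason. For $n=3$ its computation appears in [ABPR, Lemma 6.1], where it is used for eight balls.

**Lemma 3.** *Let $n\ge3$, $A,B>0$ and $c\in\mathbb R$. On $(0,1)$ put*
$$g(t)=ct+\frac At+\frac B{1-t},\qquad w(t)=(t(1-t))^{-n/2}.$$
*Then the function*
$$J(s)=\int_{\{g<s\}}\frac{w(t)}{\sqrt{s-g(t)}}\,dt$$
*is nondecreasing on $\mathbb R$. For $\lambda>0$,*
$$\sqrt{\pi\lambda}\int_0^1w(t)e^{-\lambda g(t)}dt=\int_{[\min g,\infty)}e^{-\lambda s}\,dJ(s).\tag{11}$$

*Proof.* We have $J\ge0$, and $J(s)=0$ for $s\le\min g$. Fix $s>\min g$.

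The function $g$ is strictly convex and tends to $\infty$ at $0$ and $1$. So $\{g<s\}=(t_1,t_2)$, where $t_1,t_2$ are simple zeros of $s-g$. Put $\Theta(t)=(t-t_1)(t_2-t)$. The polynomial $t(1-t)(s-g(t))$ has degree at most three. It therefore equals $\Theta L$, with $L$ affine and positive on $[t_1,t_2]$. Thus
$$w\,(s-g)^{-3/2}=f\,\Theta^{-3/2},\qquad f=L^{-3/2}\,(t(1-t))^{-(n-3)/2}.$$
On $[t_1,t_2]$, $f$ is a product of nonpositive powers of positive affine functions. So it is log-convex, and hence convex.

Take a small complex loop around $[t_1,t_2]$. On it $\sqrt{s-g}$ and $\sqrt\Theta$ have single-valued branches. Orient the loop so that $J(s)=\frac12\oint w\,(s-g)^{-1/2}dt$. The same loop works for nearby values of $s$, so we may differentiate under the integral sign. We have
$$(\sqrt\Theta)''=-\tfrac14(t_2-t_1)^2\,\Theta^{-3/2}.$$
Integrating by parts twice along the loop gives
$$J'(s)=-\frac14\oint f\,\Theta^{-3/2}dt=\frac1{(t_2-t_1)^2}\oint f''\sqrt\Theta\,dt=\frac2{(t_2-t_1)^2}\int_{t_1}^{t_2}f''\sqrt\Theta\,dt\ge0.$$

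Finally, Tonelli's theorem gives $\int e^{-\lambda s}J(s)\,ds=\sqrt{\pi/\lambda}\int_0^1we^{-\lambda g}dt$. Multiplying by $\lambda$ gives (11). ∎

**Proposition 4.** *Let $n\ge3$, and let $(y_i)$ be a contraction of $(x_i)$ in $\mathbb R^n$ with $|x_i-x_0|^2-|y_i-y_0|^2=c$ for $1\le i\le N$. Then the pair is good in $M=\mathbb R^{2n-3}$.*

*Proof.* Translate the two configurations so that $x_0=y_0=0$. In (9) take $D=2n-3$, and substitute $u=tz$ and $v=(1-t)z'$. Since $t|x_i|^2+(1-t)|y_i|^2=|y_i|^2+ct$, we get $H_i=\ell_i(u,v)+g_{u,v}(t)$, where
$$\ell_i(u,v)=|y_i|^2-2\langle u,x_i\rangle-2\langle v,y_i\rangle,\qquad g_{u,v}(t)=ct+\frac{|u|^2}t+\frac{|v|^2}{1-t}.$$
The hypothesis is what makes $\ell_i$ independent of $t$. Formula (9) becomes
$$\hat\nu_y-\hat\nu_x=(q_x-q_y)\,\pi^{-2}\iint e^{-\sum_i\alpha_i\ell_i(u,v)}\Big(\sqrt{\pi\lambda}\int_0^1w(t)e^{-\lambda g_{u,v}(t)}dt\Big)du\,dv.$$

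Apply Lemma 3 for $u,v\ne0$. This gives (5), where $\beta$ is the image of the positive measure $\pi^{-2}\,dJ_{u,v}(s)\,du\,dv$ under $h_i=\ell_i(u,v)+s$.

By Tonelli's theorem, $\hat\beta$ equals the finite factor multiplying $q_x-q_y$ in (9). On the support of $dJ_{u,v}$ we have $s\ge\min g_{u,v}$, so $s=g_{u,v}(t)$ for some $t\in(0,1)$. For that $t$ we have $h_i=H_i$ for all $i$. By (10), $\beta$ is admissible, and Lemma 2 applies. ∎

*Proof of Theorem B.* For $n=3$ we have $2n-3=3$. So part 1 follows from Proposition 4 and Lemma 1.

For even $n$, part 2 is [AL, Theorem 1.3]. Let $n=2k+1$ and $U\in\mathcal{PC}_k$. If $U$ is discontinuous at $0$, both sides of (1) equal $-\infty$. Otherwise we use [AL, Theorem 1.5]. It states that every $U\in\mathcal{PC}_{j+1}$ continuous at $0$ has the form
$$U(\rho)=\int_{\mathbb R^2}\widetilde U(\rho\gamma_s(z))\,dz,$$
with $\widetilde U\in\mathcal{PC}_j$ continuous at $0$.

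Applying this $k-1$ times gives a convex $V$ with $V(0)=0$ and $U(\rho)=\int_{\mathbb R^{2k-2}}V(\rho\gamma_s(z))\,dz$. Since $n+2k-2=2n-3$,
$$\int_{\mathbb R^n}U(\mu*\gamma_s)=\int_{\mathbb R^{2n-3}}V(\mu*\gamma_s),$$
where each Gaussian has the dimension of its domain of integration. Fubini's theorem applies because $V(t)/t$ is bounded above on bounded intervals. The same identity holds for $T_\#\mu$. Now apply Proposition 4 and Lemma 1 to $V$ in $\mathbb R^{2n-3}$. ∎

**Example.** Theorem B covers maps of $\mathbb R^3$ that cannot be realised by a continuous contraction in $\mathbb R^5$. The following is a conical variant of the simplex with flaps of Belk and Connelly [BeC].

Let $p$ range over the four vectors $(\pm1,\pm1,1)$, and $q$ over $(\pm1,0,1)$ and $(0,\pm1,1)$. Since $\langle p,q\rangle\in\{0,2\}$, the map
$$0\mapsto0,\qquad p\mapsto p,\qquad-q\mapsto q$$
is a norm-preserving contraction of nine points.

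Suppose a continuous contraction in $\mathbb R^D$ realises it. We may keep $0$ fixed. Distances that agree at both ends stay constant during the motion. So at time $t$ the other points are $A_tp$ and $B_tq$, for linear isometric embeddings $A_t,B_t:\mathbb R^3\to\mathbb R^D$. Moreover, $\langle A_tp,B_tq\rangle=0$ whenever $\langle p,q\rangle=0$.

Each $p$ is orthogonal to two independent vectors $q$, so it is an eigenvector of $B_t^{\mathsf T}A_t$. Any three of the $p$ are independent, which forces $B_t^{\mathsf T}A_t=m_tI$. The number $m_t$ moves continuously from $-1$ to $1$. When it vanishes, the points span six dimensions. Hence $D\ge6$.

## 5. Proof of Theorem C

For each Gaussian width, we construct a power diagram in which every cell carries enough Gaussian mass. The width at which this mass lies near the boundary of the corresponding ball differs from cell to cell. We therefore interpolate between $O(\sqrt n)$ diagrams, which accounts for all cells at once.

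### 5.1 Three known facts

Csikós [Cs98] proved the union inequality in (3), with arbitrary radii, for continuous contractions. We use two consequences.

**(F1)** For $\tau\ge1$,
$$\operatorname{vol}\bigcup_i B(x_i,\tau r_i)\le\tau^n\operatorname{vol}\bigcup_i B(x_i,r_i).$$
This is the union inequality for the homothety $x\mapsto x/\tau$.

**(F2)** If $(y_i)$ is a contraction of $(x_i)$ in $\mathbb R^n$, the union inequality holds for balls of $\mathbb R^{2n}$ with these centres. Indeed, the contraction can be realised continuously in $\mathbb R^{2n}$ [BC02, Lemma 1].

We also use McCann's displacement interpolation [M, Proposition 1.3 and Section 4].

**(F3)** Let $f_0,f_1$ be probability densities on $\mathbb R^n$ with finite second moments. Let $P_0$ have density $f_0$, and let $P_1$ be its image under the Brenier map from $f_0$ to $f_1$. For each $\theta\in(0,1)$, the vector $P_\theta=(1-\theta)P_0+\theta P_1$ has a density $f_\theta$, and almost surely
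$$f_\theta(P_\theta)\le f_0(P_0)^{1-\theta}f_1(P_1)^\theta.$$
This is the Jacobian equation for monotone maps, combined with $\det((1-\theta)I+\theta S)\ge(\det S)^\theta$ for positive semidefinite $S$.

### 5.2 A power diagram for each width

Write $\Omega_x=\bigcup B(x_i,r_i)$ and $\Omega_y=\bigcup B(y_i,r_i)$. If $x_i=x_j$, then $y_i=y_j$ and we may delete the smaller ball. So assume that the $x_i$ are distinct.

Partition $\Omega_y$ into measurable sets $A_i\subseteq B(y_i,r_i)$, and put $m_i=\operatorname{vol}A_i$. Deleting the indices with $m_i=0$ preserves $\operatorname{vol}\Omega_y$ and does not increase $\operatorname{vol}\Omega_x$. So assume that all $m_i>0$.

For $u\in\mathbb R^N$, define the power cells
$$C_i(u)=\{z:\ |z-x_i|^2-u_i\le|z-x_j|^2-u_j\text{ for all }j\}.$$
They partition $\mathbb R^n$ up to null sets. The defining inequalities are affine in $(z,u)$, so for $0\le\theta\le1$,
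$$(1-\theta)C_i(u)+\theta C_i(u')\subseteq C_i((1-\theta)u+\theta u').\tag{12}$$

The next proof adapts the standard variational construction of power diagrams with prescribed masses.

**Lemma 5.** *For every $\lambda>0$ there is $u\in\mathbb R^N$ such that*
$$\int_{C_i(u)}e^{\lambda(r_i^2-|z-x_i|^2)}dz\ge m_i\qquad\text{for every }i.$$

*Proof.* Put $g_i(z)=e^{\lambda(r_i^2-|z-x_i|^2)}$. For $b\in[0,\infty)^N$ let $Z(b)=\int\max_ib_ig_i$.

The superlevel sets of $(z,z')\mapsto e^{-\lambda|z'|^2}\max_ib_ig_i(z)$ are unions of balls in $\mathbb R^{2n}$, with radii that do not depend on the centres. Apply (F2) to each superlevel set, integrate over the levels, and cancel the factor $\int e^{-\lambda|z'|^2}dz'$. This gives
$$Z(b)\ge\int\max_ib_ie^{\lambda(r_i^2-|z-y_i|^2)}dz\ge\sum_ib_im_i.$$
The second inequality holds because the integrand is at least $b_i$ on $A_i$.

Let $b$ minimise $Z$ on the simplex $\{b\ge0:\sum b_im_i=1\}$. Then $Z(b)\ge1$.

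Suppose that $b_i=0$ for some $i$. Since $\max_jb_jg_j>0$ everywhere, dominated convergence gives
$$Z(b+\varepsilon e_i)-Z(b)=\int\big(\varepsilon g_i-\max_jb_jg_j\big)_+=o(\varepsilon).$$
By homogeneity, $Z$ is then smaller at $(b+\varepsilon e_i)/(1+\varepsilon m_i)$ for small $\varepsilon>0$. This is a contradiction, so all $b_i>0$.

Put $u_i=r_i^2+\lambda^{-1}\log b_i$. The index $i$ attains $\max_jb_jg_j$ exactly on $C_i(u)$, and ties form a null set. So $Z$ is differentiable at $b$, with $\partial_iZ(b)=\int_{C_i(u)}g_i$. By the Lagrange multiplier rule, $\partial_iZ(b)=\Lambda m_i$ for a constant $\Lambda$. Finally,
$$\Lambda=\sum_i b_i\,\partial_iZ(b)=Z(b)\ge1.\qquad∎$$

### 5.3 An estimate for a single cell

**Lemma 6.** *Let $0<r\le1$, $B=B(0,r)$ and $m>0$. Let $K_1,\dots,K_J\subseteq\mathbb R^n$ be convex sets with*
$$G_j:=\int_{K_j}e^{j^2(r^2-|p|^2)}dp\ge m.$$
*Put $K_{j,\theta}=(1-\theta)K_j+\theta K_{j+1}$. Then*
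$$\begin{aligned}m\le{}& e\sum_{j=1}^J\operatorname{vol}(K_j\cap B)+\int_{K_J\setminus B}e^{J^2(r^2-|p|^2)}dp\\&+64\sum_{j=1}^{J-1}\frac{(j+1)^2}j\int_0^1\frac{\operatorname{vol}(K_{j,\theta}\cap B)}{\sqrt{\theta(1-\theta)}}\,d\theta.\end{aligned}\tag{13}$$

*Proof.* Let $f_j=G_j^{-1}e^{j^2(r^2-|p|^2)}\mathbf 1_{K_j}$. Take $P_1$ with density $f_1$. Let $P_{j+1}$ be the image of $P_j$ under the Brenier map from $f_j$ to $f_{j+1}$. Put
$$R_j=|P_j|,\qquad\ell_j=j^2(R_j^2-r^2).$$
Then $1/f_j(P_j)\ge me^{\ell_j}$ almost surely.

If a random vector $P$ has density $f$ and lies in $K$ almost surely, then
$$\operatorname{vol}(K\cap B)\ge\mathbb E\big[\mathbf 1_B(P)/f(P)\big].\tag{14}$$

Consider the events
$$E_j=\{R_j\le r,\ \ell_j\ge-1\}\ \ (j\le J),\qquad E=\{R_J>r\},$$
$$F_j=\{R_j>r,\ \ell_{j+1}<-1\}\ \ (j<J).$$
They cover the probability space. Indeed, outside $E$ there is a first index $k$ with $R_k\le r$. If $\ell_k\ge-1$, then $E_k$ occurs. Otherwise $k\ge2$, because $\ell_1\ge-r^2\ge-1$, and then $F_{k-1}$ occurs.

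By (14), $m\,\mathbb P(E_j)\le e\operatorname{vol}(K_j\cap B)$. Also $m\,\mathbb P(E)\le G_J\,\mathbb P(E)$, which is the second term of (13). It remains to bound $m\,\mathbb P(F_j)$.

Fix $j<J$, and put
$$R(\theta)=(1-\theta)R_j+\theta R_{j+1},\qquad\ell(\theta)=(1-\theta)\ell_j+\theta\ell_{j+1}.$$
The vector $(1-\theta)P_j+\theta P_{j+1}$ lies in $K_{j,\theta}$ and has norm at most $R(\theta)$. So (F3) and (14) give
$$\operatorname{vol}(K_{j,\theta}\cap B)\ge m\,\mathbb E\big[\mathbf 1_{\{R(\theta)\le r\}}e^{\ell(\theta)}\big].$$
By Tonelli's theorem, it suffices to show that on $F_j$,
$$\int_0^1\mathbf 1_{\{R(\theta)\le r\}}\frac{e^{\ell(\theta)}}{\sqrt{\theta(1-\theta)}}\,d\theta\ge\frac j{64(j+1)^2}.\tag{15}$$

Work on $F_j$. Put $k=j+1$, $\Delta=R_j-R_{j+1}>0$ and $\varepsilon=r-R(\theta)$. As $\theta$ runs over $[0,1]$, $\varepsilon$ increases at rate $\Delta$ from a negative value to
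$$r-R_{j+1}\ge\frac{r^2-R_{j+1}^2}2>\frac1{2k^2}.$$
Direct expansion gives
$$\ell(\theta)=j^2\big(R(\theta)^2-r^2\big)+j^2\theta(1-\theta)\Delta^2-\theta(2j+1)\big(r^2-R_{j+1}^2\big).$$

Suppose $\varepsilon\ge0$. Since $r\le1$,
$$r^2-R(\theta)^2\le2\varepsilon,\qquad r^2-R_{j+1}^2\le2\varepsilon+2(1-\theta)\Delta.$$
Put $w=j\Delta\sqrt{\theta(1-\theta)}$. Using $2(2j+1)\le6j$ and $\sqrt{\theta(1-\theta)}\le\frac12$, we obtain
$$\ell(\theta)\ge-2k^2\varepsilon+w^2-3w.$$
Moreover, $w^2-3w\ge w-4\ge\log w-3$. Hence
$$\frac{e^{\ell(\theta)}}{\sqrt{\theta(1-\theta)}}\ge e^{-3}\,j\Delta\,e^{-2k^2\varepsilon}.$$
Since $\Delta\,d\theta=d\varepsilon$, the left side of (15) is at least
$$e^{-3}j\int_0^{1/(2k^2)}e^{-2k^2\varepsilon}d\varepsilon=\frac{1-e^{-1}}{2e^3}\cdot\frac j{k^2}\ge\frac j{64k^2}.$$
This proves (15) and the lemma. ∎

### 5.4 Comparable radii

Suppose $\max r_i\le2\min r_i$. By scaling, assume that all $r_i\in[\frac12,1]$. Put $J=\lceil2\sqrt n\rceil\le3\sqrt n$.

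For $1\le j\le J$, let $u^j$ be given by Lemma 5 with $\lambda=j^2$. For each $i$, apply Lemma 6 with $r=r_i$, $m=m_i$ and $K_j=C_i(u^j)-x_i$. We now sum (13) over $i$. The left sides add up to $\operatorname{vol}\Omega_y$.

For every $u$,
$$\sum_i\operatorname{vol}\big(C_i(u)\cap B(x_i,r_i)\big)\le\operatorname{vol}\Omega_x.$$
We also have $\int_0^1(\theta(1-\theta))^{-1/2}d\theta=\pi$ and
$$\sum_{j=1}^{J-1}\frac{(j+1)^2}j\le\sum_{j=1}^{J-1}(j+3)\le J^2.$$
By (12), the first and third terms of (13) therefore contribute at most $(eJ+64\pi J^2)\operatorname{vol}\Omega_x$.

For the second term, put
$$\sigma(z)=n\min_i\Big(\frac{|z-x_i|^2}{r_i^2}-1\Big)_+.$$
We have $J^2r_i^2\ge n$, and the cells $C_i(u^J)$ overlap only in null sets. So the second terms add up to at most
$$\int e^{-\sigma}=\int_0^\infty e^{-s}\operatorname{vol}\{\sigma\le s\}\,ds\le\operatorname{vol}\Omega_x\int_0^\infty e^{-s}\Big(1+\frac sn\Big)^{n/2}ds\le2\operatorname{vol}\Omega_x,$$
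where the first inequality is (F1). Altogether,
$$\operatorname{vol}\Omega_y\le(64\pi J^2+eJ+2)\operatorname{vol}\Omega_x\le2000\,n\operatorname{vol}\Omega_x.\tag{16}$$

### 5.5 Arbitrary radii

Balls of radius zero may be ignored. Go through the remaining indices in order of decreasing radius. Keep $i$ unless $B(x_i,r_i)$ meets an already kept ball $B(x_l,r_l)$ with $r_l\ge2nr_i$.

If $i$ is discarded because of $l$, then $|y_i-y_l|\le|x_i-x_l|\le r_i+r_l$. Hence
$$B(y_i,r_i)\subseteq B\big(y_l,(1+1/n)r_l\big).$$
By (F1),
$$\operatorname{vol}\Omega_y\le e\,\operatorname{vol}\bigcup_{i\text{ kept}}B(y_i,r_i).$$

Split the kept indices into the classes $I_k=\{i:2^{k-1}<r_i\le2^k\}$, $k\in\mathbb Z$. Two kept balls $B(x_i,r_i)$ with a common point have radii in ratio less than $2n$. So each point of $\Omega_x$ is covered by at most $\log_2(8n)$ classes. Applying (16) to each class gives
$$\operatorname{vol}\Omega_y\le2000\,e\,n\sum_k\operatorname{vol}\bigcup_{i\in I_k}B(x_i,r_i)\le C_n\operatorname{vol}\Omega_x,\tag{17}$$
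where $C_n=2000\,e\,n\log_2(8n)$.

### 5.6 Energies

Fix a profile $\kappa$ and $a>0$. Take a Poisson process on $\operatorname{supp}\mu\times(0,\kappa(0))$ with the finite intensity $a^{-1}\,d\mu(x)\,dt$. To each of its points $(x,t)$, attach the set
$$\{z:\kappa(|z-x|)>t\}.$$
This is a ball centred at $x$, whose radius is finite and depends only on $t$.

A given point $z$ is covered with probability $1-e^{-\kappa*\mu(z)/a}$. If every centre $x$ is replaced by $Tx$, this probability becomes $1-e^{-\kappa*T_\#\mu(z)/a}$. Taking expectations in (17) gives
$$\int\big(1-e^{-\kappa*T_\#\mu/a}\big)\le C_n\int\big(1-e^{-\kappa*\mu/a}\big).$$
For $t\ge0$ we have $(1-e^{-1})\min(t,1)\le1-e^{-t}\le\min(t,1)$. Therefore
$$\int\min(\kappa*T_\#\mu,a)\le\frac{C_n}{1-e^{-1}}\int\min(\kappa*\mu,a).$$
Nonnegative combinations and monotone convergence extend this to every $\Phi\in\mathcal C$, as in Section 1.1. This completes the proof of Theorem C. ∎
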